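\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Oo{\mathcal O}
\newcommand\Di{\mathcal D^\infty}
\newcommand\Db{\mathsf D^{\mathrm b}}
\newcommand\RHom{\mathrm R\mathcal Hom}
\newcommand\RG{\mathrm R\Gamma}
\newcommand\Lotimes{\otimes^{\mathbb L}}
\newcommand\Ext{{\textstyle\bigwedge}}
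\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Finitary sheaves and operators of infinite order]{Finitary sheaves, local cohomology and differential operators of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which sheaves with stalks of finite or countable dimension are solution complexes of perfect complexes over the ring $\Di$ of holomorphic differential operators of infinite order. A bounded complex of sheaves $F$ is called finitary if the restriction maps in its cohomology to relatively compact open subsets have finite rank. No constructibility is assumed. We show that $F$ is finitary if and only if $\RHom(F,\Oo)$ is perfect over $\Di$, and that this yields a Riemann--Hilbert equivalence of categories. As applications, we prove that the local cohomology of $\Oo$ along a closed set is perfect exactly when the set is cohomologically locally connected, and that every Jordan domain is, locally, the exact domain of existence of the solutions of a finite system of infinite order.
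\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The setting of this article is Sato's theory of linear differential equations of infinite order. On a complex manifold $X$, the sheaf of rings $\Di$ consists of the series $\sum a_\alpha(z)\partial^\alpha$ whose coefficients decay so fast that they act locally on the sheaf $\Oo$ of holomorphic functions. A finite system of such equations, with its compatibility conditions, is encoded by a \emph{perfect complex} $M$ of $\Di$-modules. Its solutions form the complex of sheaves $\Sol(M)=\RHom_{\Di}(M,\Oo)$. The Riemann--Hilbert problem asks which complexes of sheaves arise in this way, and whether they determine the system. For holonomic systems it was solved by Kashiwara \cite{Kas} and Mebkhout \cite{Meb}: one obtains the $\C$-constructible complexes, and $M$ is recovered as $\RHom(\Sol(M),\Oo)$.

Infinite order allows much more. Sato's local characterisation of the theta function \cite{Sat,SKK83} is a system whose solutions exist only on the upper half plane. Sato, Kashiwara and Kawai \cite{SKK84} proved that if the characteristic variety of $M$ lies in a real subanalytic Lagrangian set, then $\Sol(M)$ is $\R$-constructible. Kawai \cite{Kaw} raised the problem of finding such systems beyond those attached to theta functions, which are also the subject of Kapranov's recent work \cite{Kap}. In another direction, Prosmans and Schneiders \cite{PS} showed that every perfect complex can be reconstructed from its solution complex, provided that one remembers the topology of the latter. These results do not say which sheaves occur, and we know of no published answer to that question.

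We give the answer for all systems whose local solution spaces have finite or countable dimension. It involves no stratification, and is purely topological. Call a bounded complex of sheaves $F$ \emph{finitary} if $H^j(U,F)\to H^j(V,F)$ has finite rank whenever $V$ is relatively compact in $U$. Our main result, Theorem \ref{thm:main}, states that
\[
F\text{ is finitary}\iff \RHom(F,\Oo)\text{ is perfect over }\Di ,
\]
and that $\Sol$ is an anti-equivalence from the category of such systems onto the category of finitary complexes. In particular, the former category depends only on the topological space underlying $X$.

We now describe the contents of the individual sections.

Section \ref{sec:prelim} recalls what we need about $\Di$ and about finitary complexes. For constant coefficients the finiteness condition is due to Wilder \cite{Wil}; see also \cite[II.17]{Bre}. In Section \ref{sec:perfect} we prove that the condition is necessary, and that a system satisfying it can be reconstructed without reference to topologies. The reconstruction uses the kernel of the diagonal, following Kashiwara--Kawai \cite{KK} and Prosmans--Schneiders \cite{PS}.

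The main work is to construct the systems. Section \ref{sec:sequences} provides two building blocks. The first is a class of perfect modules, consisting of sequences of holomorphic functions with exponential bounds. We resolve them one variable at a time by two-term complexes, whose exactness comes from a division with estimates. This is the technique used for the diagonal by Taylor \cite{Tay} and in \cite[Sections 4 and 5]{BM}. The second is a Koszul complex of difference operators which resolves the constant sheaf on a box. It is modelled on the way in which Sato's equations act on the coefficients of the theta series.

In Section \ref{sec:existence} we resolve a finitary complex by infinitely many boxes, and then reduce the result to a perfect complex. For each frequency $\xi$ the boxes are filtered by half-spaces orthogonal to $\xi$. As in the theory of tame persistence modules \cite{CSGO}, this filtered complex has finite-dimensional models of any prescribed precision. Operators of infinite order tolerate errors of size $e^{o(|\xi|)}$, so the precision may improve as slowly as we please when $\xi\to\infty$. This is why no regularity of the sheaf is needed.

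The applications are in Section \ref{sec:local}. We show that $\RG_Z(\Oo)$ is perfect if and only if the closed set $Z$ is cohomologically locally connected. We deduce that the holomorphic functions on any Jordan domain, or on any pseudoconvex domain with continuous boundary, form a finitely presented $\Di$-module up to the boundary. For a compact plane set with connected complement, we obtain an algebraic criterion for local connectedness.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a second countable complex manifold of dimension $n\geq1$, and $\Omega$ is its sheaf of holomorphic $n$-forms. Sheaves are sheaves of complex vector spaces, and our notation for them follows \cite{KS}. Countable includes finite. We write $V\Subset U$ if $V$ is relatively compact in $U$. The projections $X\times X\to X$ are $q_1,q_2$, and $\Delta\colon X\to X\times X$ is the diagonal.

\subsection{Differential operators of infinite order}

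We use the following standard facts, for which see \cite{SKK73,Bjo}. In (D1)--(D3), $U\subseteq\C^n$ is open and $K\subseteq U$ is any compact subset.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item The map $P\mapsto P(e^{z\cdot\zeta})$ identifies $\Di(U)$ with the holomorphic functions $v$ on $U\times\C^n$ such that $|v(z,\zeta)|\leq C_{K,\varepsilon}e^{\operatorname{Re}z\cdot\zeta+\varepsilon|\zeta|}$ for $z\in K$ and all $\varepsilon>0$.
\item For $P\in\Di(U)$ and small $r>0$ there is a $C$ such that $|Pv(z)|\leq C\sup_{|w-z|\leq r}|v(w)|$ for $z\in K$ and $v\in\Oo(U)$.
\item The Koszul complex of left multiplication by $\partial_1,\dots,\partial_n$ on $\Di(U)$ resolves the right module $\Omega(U)$. The class of a function $g$ is $g\,dz$, where $dz=dz_1\wedge\dots\wedge dz_n$.
\item The sheaf $\mathcal K=\Oo^{(0,n)}_{X\times X}$ is a $(q_1^{-1}\Di,q_2^{-1}\Di)$-bimodule, and $\Delta^!\mathcal K[n]\cong\Di$ as bimodules.
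\end{enumerate}

\begin{definition}\label{def:perfect}
A \emph{finite projective complex} is a bounded complex of direct summands of free $\Di$-modules of finite rank. An object of $\Db(\Di)$ is \emph{perfect} if it is locally isomorphic to finite projective complexes, lying in a range of degrees independent of the point.
\end{definition}

A morphism in the derived category out of a finite projective complex is locally given by a chain map. Thus germs of perfect complexes at $x$ form the category of perfect complexes over the ring $\Di_x$. In particular, perfect complexes are closed under cones and direct summands; compare \cite[Expos\'e I]{SGA}. The references \cite{SKK84,Kap} work with free modules, and we address this difference in Remark \ref{rem:free}.

Let $\DR(M)=\Omega_X^\bullet\otimes_\Oo M$ be the de Rham complex, with $p$-forms in degree $p$. Then $\DR(\Oo)\cong\C_X$, and $\DR(M)\cong\Omega\Lotimes_{\Di}M[-n]$ by (D3). If $M$ is perfect, so is its dual $M^*=\RHom_{\Di}(M,\Di)\otimes_\Oo\Omega^{-1}[n]$, and
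\begin{equation}\label{eq:dual}
M^{**}\cong M,\qquad \Sol(M)\cong\DR(M^*).
\end{equation}

\subsection{Finitary complexes}

Here only the topology of $X$ matters. We abbreviate $H^j(U,F)$ to $H^j(U)$. The next lemma is Wilder's argument with arbitrary coefficients.

\begin{lemma}\label{lem:wilder}
For $F\in\Db(\C_X)$ the following are equivalent.
\begin{enumerate}
\item Every neighbourhood $U$ of a point contains a neighbourhood $V$ of that point such that all the maps $H^j(U)\to H^j(V)$ have finite rank.
\item $H^j(K)\to H^j(K')$ has finite rank for all $j$ and all compact sets with $K'\subseteq\inte K$.
\item $H_c^j(V)\to H^j_c(U)$ has finite rank for all $j$ and all open sets $V\Subset U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use an elementary observation. Given morphisms from the first to the second to the third of three exact sequences $A_i\to B_i\to C_i$, if $C_1\to C_2$ and $A_2\to A_3$ have finite rank, then so has $B_1\to B_3$.

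Assume (1). We prove (2) by induction on $j$. Call a compact set $S\subseteq\inte K$ good if it has a compact neighbourhood $L\subseteq K$ for which $H^j(K)\to H^j(L)$ has finite rank. Every point of $\inte K$ has a good neighbourhood, so it suffices to show that the union of good sets $S_1,S_2$ is good. Let $L_1,L_2$ be as in the definition, and choose compact neighbourhoods $L_i'\subseteq\inte L_i$ of $S_i$. The classes in $H^j(K)$ that vanish on $L_1$ and $L_2$ form a subspace of finite codimension. By Mayer--Vietoris, their restrictions to $L_1\cup L_2$ come from $H^{j-1}(L_1\cap L_2)$. This space has finite-dimensional image in $H^{j-1}(L'_1\cap L'_2)$ by induction. Hence $H^j(K)\to H^j(L_1'\cup L_2')$ has finite rank. It is clear that (2) implies (1).

Now take open sets $V_1\Subset V_2\Subset V_3$ and compact sets $K_1,K_2,K_3$ with $K_{i+1}\subseteq\inte K_i$. To deduce (3) from (2), arrange that $V_1=V$, $V_3\Subset U$ and $V_3\subseteq K_3$, and apply the observation to
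\[H^{j-1}(K_i\setminus V_i)\to H^j_c(V_i)\to H^j(K_i).\]
To deduce (2) from (3), arrange that $K_1=K\subseteq V_1$ and $K_3=K'$, and apply it to $H^j_c(V_i)\to H^j(K_i)\to H^{j+1}_c(V_i\setminus K_i)$.
\end{proof}

\begin{definition}
A complex satisfying these conditions is called \emph{finitary}. We denote the full subcategory of finitary complexes by $\Db_{\mathrm{fin}}(\C_X)$.
\end{definition}

By interlacing open and compact sets, (2) is equivalent to the condition in the introduction. Being finitary is local by (1), and is preserved by proper direct images by (2). The stalks of a finitary complex are countable colimits along maps of finite rank, so they have countable dimension. Put $F^\vee=\RHom(F,\C_X)$. Verdier duality gives
\begin{equation}\label{eq:verdier}
H^j(U,F^\vee)\cong H_c^{2n-j}(U,F)^*,
\end{equation}
so $F$ is finitary if and only if $F^\vee$ is.

Cutting a finitary complex off along a ball may destroy the condition. The following lemma serves as a substitute.

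\begin{lemma}\label{lem:extension}
Let $G$ be finitary on an open set $X\subseteq\C^n$ and let $x\in X$. There is a finitary complex $G'$ on $\C^n$ with compact support such that $G$ is a direct summand of $G'$ near $x$. The range of degrees of $G'$ is bounded in terms of $n$ and that of $G$.
\end{lemma}

\begin{proof}
Choose balls $B\Subset\inte K$ and $K\subseteq V\Subset X$ centred at $x$, with $B,V$ open and $K$ compact, and a point $p\notin\overline B$. Let $f\colon V\to\C^n$ be continuous, equal to the identity near $\overline B$ and to $p$ on $V\setminus K$. Then $G_1=\mathrm Rf_!(G|_V)$ has compact support. It is finitary away from $p$, because $f$ is proper over $\C^n\setminus\{p\}$. Since $B$ is open and closed in $f^{-1}(B)$, the complex $G|_B$ is a direct summand of $G_1|_B$.

The map $H_c^j(V,G)\to H^j(K,G)$ has finite rank. Hence the image of $H^j_c(V\setminus K,G)$ in $H^j_c(V,G)=H^j(\C^n,G_1)$ has finite codimension. Choose a graded subspace $E\subseteq H^*_c(V\setminus K,G)$ mapping isomorphically onto this image. As $\mathrm Rf_!(G_{V\setminus K})$ is the skyscraper at $p$ with stalk $\RG_c(V\setminus K,G)$, we get a morphism $E_p\to G_1$. Its cone $G'$ agrees with $G_1$ away from $p$, and $H^*(\C^n,G')$ is finite-dimensional.

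It remains to check Lemma \ref{lem:wilder}(1) at $p$. For compact neighbourhoods $N'\subseteq\inte N$ of $p$, consider the exact sequence
\[H^j(\C^n,G')\to H^j(N,G')\to H_c^{j+1}(\C^n\setminus N,G')\]
and its analogue for $N'$. The map between the last terms has finite rank, by condition (3) on $\C^n\setminus\{p\}$ and the compactness of the support. The first terms are finite-dimensional. So the map between the middle terms has finite rank.
\end{proof}

\section{Properties of perfect complexes}\label{sec:perfect}

In this section we prove the necessity and uniqueness parts of the main theorem. It is convenient to work first with the covariant functor $\DR$. The candidate for its inverse is
\[\Phi\colon\Db(\C_X)\to\Db(\Di),\qquad \Phi(G)=\Delta^!(\Oo\boxtimes G)[2n],\]
where $\Di$ acts on the first factor. It commutes with restriction to open subsets.

\begin{lemma}\label{lem:Phi}
There are natural isomorphisms $\DR(\Phi(G))\cong G$ for all $G$, and $\Phi(F^\vee)\cong\RHom(F,\Oo)$ for finitary $F$.
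\end{lemma}

\begin{proof}
Since the sheaves of forms are locally free, $\DR$ commutes with $\Delta^!$. Therefore $\DR(\Phi(G))\cong\Delta^!q_2^{-1}G[2n]\cong\Delta^!q_2^!G\cong G$.

For the second claim, consider the morphism $\Oo\boxtimes F^\vee\to\RHom(q_2^{-1}F,q_1^{-1}\Oo)$ of complexes of $q_1^{-1}\Di$-modules. By Verdier duality, it induces on a stalk the colimit, over shrinking polydiscs $W$ and $V$, of the inclusions
\[\Oo(W)\otimes H^{2n-j}_c(V,F)^*\to\Hom(H_c^{2n-j}(V,F),\Oo(W)).\]
Their images consist of the maps of finite rank. So the colimit is bijective by Lemma \ref{lem:wilder}(3). Applying $\Delta^![2n]$ turns the target into $\RHom(F,\Delta^!q_1^!\Oo)=\RHom(F,\Oo)$.
\end{proof}

Let $P$ be a finite projective complex on a coordinate chart and put $T=\Omega\otimes_{\Di}P$, so that $\DR(P)\cong T[-n]$. For a polydisc $V$ in the chart, the terms of $T(V)$ are images of continuous idempotents on spaces $\Omega(V)^r$. Thus $T(V)$ is a complex of Fr\'echet spaces computing $\RG(V,T)$. We write $Z^j(V)$ for its space of cocycles.

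\begin{proposition}\label{prop:reconstruction}
Let $M$ be perfect and suppose that the cohomology of $\DR(M)$ has stalks of countable dimension. Then $\DR(M)$ is finitary, and there is a natural isomorphism $\Phi(\DR(M))\cong M$.
\end{proposition}

\begin{proof}
Represent $M$ by $P$ near a point $x$, and fix $j$ and a small polydisc $U\ni x$. Choose germs of cocycles $t_1,t_2,\dots$ spanning $H^j(T_x)$. Choose polydiscs $V_m\subseteq U$ shrinking to $x$ such that $t_1,\dots,t_m\in Z^j(V_m)$. Consider the Fr\'echet spaces
\[E_m=\Bigl\{(t,w,a)\in Z^j(U)\times T^{j-1}(V_m)\times\C^m: t|_{V_m}=dw+\sum a_lt_l\Bigr\}.\]
Their projections cover $Z^j(U)$. By the theorems of Baire and Banach, one projection $E_m\to Z^j(U)$ is surjective. In particular $H^j(U,T)\to H^j(V_m,T)$ has finite rank, so $\DR(M)$ is finitary.

Next, we claim that the natural morphism
\begin{equation}\label{eq:kunneth}
\Oo\boxtimes(\Omega\Lotimes_{\Di}M)\to\mathcal K\Lotimes_{q_2^{-1}\Di}q_2^{-1}M
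\end{equation}
is an isomorphism. On the stalk at $(y,x)$, it is the colimit over polydiscs of the inclusions $\Oo(W)\otimes T(U)\to\Oo(W,T(U))$. A cocycle of the target is a holomorphic map $W\to Z^j(U)$. As $\Oo(W,-)=\Oo(W)\mathbin{\widehat\otimes}-$ preserves surjections of Fr\'echet spaces \cite{Gro}, it lifts to a holomorphic map $W\to E_m$. So on $W\times V_m$ it is cohomologous to a finite sum $\sum a_l\otimes t_l$. This proves surjectivity on cohomology. For injectivity, suppose that $\sum a_l\otimes t'_l$ is a coboundary in the target, where the $a_l\in\Oo(W)$ are linearly independent. Evaluating at points of $W$ shows that each $t'_l$ is a coboundary.

Finally, the natural morphism $(\Delta^!\mathcal K)\Lotimes_{\Di}M\to\Delta^!(\mathcal K\Lotimes_{q_2^{-1}\Di}q_2^{-1}M)$ is an isomorphism for $M=\Di$, and hence for perfect $M$. Applying $\Delta^![n]$ to \eqref{eq:kunneth} and using (D4) gives $\Phi(\DR(M))\cong M$.
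\end{proof}

\begin{proposition}\label{prop:necessary}
If $F\in\Db(\C_X)$ and $M=\RHom(F,\Oo)$ is perfect, then $F$ is finitary.
\end{proposition}

\begin{proof}
We have $\DR(M)\cong F^\vee$. Represent $F$ by a bounded complex of c-soft sheaves, and $M$ by $\mathcal Hom(F,I)$, where $I$ is an injective resolution of the $\Di$-module $\Oo$. The terms of $I$ are also injective as sheaves of vector spaces. Let $V\Subset U$ be polydiscs, so small that on $U$ there is a quasi-isomorphism $P\to M$ with $P$ finite projective. Classes in $H^j(V,F^\vee)$ are represented by elements of $Z^{j-n}(V)$. We claim that the pairing \eqref{eq:verdier} with a fixed $e\in H_c^{2n-j}(V,F)$ is a continuous linear form on $Z^{j-n}(V)$.

Put $A=\Di(V)$. Evaluation on a compactly supported cocycle representing $e$ gives a chain map of $A$-modules
\[P(V)\to M(V)\to\Gamma_c(V,I)[2n-j].\]
By Serre duality, $\Gamma_c(V,I)$ has cohomology only in degree $n$, where it is the continuous dual $H=\Omega(V)'$. Since $P(V)$ is a bounded complex of projective $A$-modules, our morphism is represented in the derived category by an $A$-linear map $\tilde e\colon P^{j-n}(V)\to H$.

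Now pass to the Koszul complexes of $\partial_1,\dots,\partial_n$. That of $I$ is an injective resolution of $\C_X$. We therefore obtain the pairing with $e$, with values in $H^{2n}_c(V,\C)=H/\sum\partial_iH$. Evaluation on $dz$ is a non-zero linear form on this one-dimensional space. So, up to a constant, the pairing with $e$ is induced by the form $p\mapsto\ip{\tilde e(p)}{dz}$ on $P^{j-n}(V)$, which descends to $T^{j-n}(V)$ by (D3). Extend $\tilde e$ to a module $A^r$ having $P^{j-n}(V)$ as a summand, and let $\varphi_1,\dots,\varphi_r\in H$ be the images of the basis. On $\Omega(V)^r$ the form is $(\omega_l)\mapsto\sum\ip{\varphi_l}{\omega_l}$, which is continuous. This proves the claim.

Suppose that $e_1,e_2,\dots\in H_c^{2n-j}(V,F)$ have linearly independent images in $H_c^{2n-j}(U,F)$. By the claim there are $C_m>0$ with $|\ip{e_m}{t}|\leq C_m\sup_V|t|$ for all $t\in Z^{j-n}(U)$. By \eqref{eq:verdier} on $U$, there is such a $t$ with $\ip{e_m}{t}=mC_m$ for all $m$. This is impossible, since $t$ is bounded on $V$. Hence $H^j(U,F^\vee)\to H^j(V,F^\vee)$ has finite rank. So $F^\vee$ is finitary, and therefore $F$ is.
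\end{proof}

\section{Sequence modules and exactness of division sequences}\label{sec:sequences}

This section constructs the modules out of which our systems are built. We identify $\C^n$ with $\R^{2n}$ and write $\ip{\cdot}{\cdot}$ for the Euclidean inner product.

\subsection{Sparse families of frequencies}

\begin{definition}\label{def:L}
Let $\xi=(\xi_i)_{i\in I}$ be a family of vectors in $\R^{2n}$, with repetitions allowed. It is \emph{sparse} if $\#\{i:|\xi_i|\leq R\}=O(R^{1/4})$ as $R\to\infty$. Let $L(\xi)$ be the sheaf on $\C^n$ whose sections over $U$ are the families $(v_i)\in\Oo(U)^I$ such that
\[|v_i(z)|\leq C_{K,\varepsilon}\,e^{-\ip{\xi_i}{z}+\varepsilon|\xi_i|}\qquad(z\in K,\ i\in I)\]
for all compact $K\subseteq U$ and all $\varepsilon>0$. Let $\Lambda(\xi)\subseteq L(\xi)$ be the subsheaf of locally constant families.
\end{definition}

By (D2), $L(\xi)$ is a $\Di$-module for the componentwise action. Moving $z$ a little in the direction of $\xi_i$ shows that
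\begin{equation}\label{eq:stalk}
\Lambda(\xi)_x=\bigl\{(c_i):|c_i|\leq Ce^{-\ip{\xi_i}{x}-\delta|\xi_i|}\text{ for some }C,\delta>0\bigr\}.
\end{equation}

\begin{lemma}\label{lem:poincare}
The inclusion $\Lambda(\xi)\to\DR(L(\xi))$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $(\omega_i)$ be a family of closed forms of positive degree, satisfying the bounds on the ball $B(x,2r)$. Choose a point $y_i$ where $\ip{\xi_i}{\cdot}$ is maximal on $\overline{B(x,r)}$. Take the primitive of $\omega_i$ given by radial integration from $y_i$. For $z\in B(x,r)$, the weight $e^{-\ip{\xi_i}{\cdot}}$ on the segment from $y_i$ to $z$ is largest at $z$. So the primitives satisfy the same bounds on $B(x,r)$.
\end{proof}

\begin{proposition}\label{prop:Lperfect}
If $\xi$ is sparse, then $L(\xi)$ is perfect, and is locally isomorphic to a finite projective complex in degrees $[-n,0]$.
\end{proposition}

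\begin{proof}
Let $S=\{a^3+\sqrt{-1}\,b^3:a,b\text{ odd integers}\}\subseteq\C$. Its points are at mutual distance at least $2$, and $O(R^{2/3})$ of them have modulus at most $R$. Put $f(t)=\prod_{w\in S}(1-t/w)$. Let $t$ be large and at distance at least $1/2$ from $S$. The factors with $|w|\geq2|t|$ contribute $O(|t|^{2/3})$ to $\log|f(t)|$. Each of the other factors has modulus between $1/(4|t|)$ and $1+|t|$. Hence
\begin{equation}\label{eq:f}
\log|f(t)|=o(|t|)\qquad\text{when }\operatorname{dist}(t,S)\geq1/2.
\end{equation}
The maximum principle on the discs of radius $1/2$ around $S$ now gives, for all $t\in\C$ and $w\in S$,
\[|f(t)|+|f(t)/(t-w)|\leq C_\varepsilon e^{\varepsilon|t|},\qquad |1/f'(w)|\leq C_\varepsilon e^{\varepsilon|w|}.\]

For $0\leq p\leq n$, let $\mathcal E_p$ be the sheaf of functions $v(z,\zeta)$, with $\zeta\in S^p\times\C^{n-p}$, which are holomorphic in $z,\zeta_{p+1},\dots,\zeta_n$ and satisfy the bound in (D1). The ring $\Di$ acts in the variable $z$, and $\mathcal E_0\cong\Di$. We claim that
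\begin{equation}\label{eq:division}
0\to\mathcal E_{p-1}\xrightarrow{f(\zeta_p)}\mathcal E_{p-1}\to\mathcal E_p\to0
\end{equation}
is exact, where the second map is restriction. If $v$ vanishes for $\zeta_p\in S$, then $v/f(\zeta_p)$ satisfies the bound by \eqref{eq:f} and the maximum principle. So only surjectivity is at issue.

Let $v=e^{z\cdot\zeta}u$ be a section of $\mathcal E_p$ near a compact ball $K$. Write $\zeta=(w,\zeta')$, with $w=\zeta_p\in S$. There is an increasing function $\varphi(r)=o(r)$, $\varphi\geq0$, such that $|u|\leq e^{\varphi(|w|)+\varphi(|\zeta'|)}$ for $z\in K$. Choose integers $N_w\geq0$ with $N_w=o(|w|)$ and $\sum_we^{\varphi(|w|)-N_w}/|f'(w)|<\infty$, and put
\[g(z,t,\zeta')=\sum_{w\in S}u(z,w,\zeta')\,\frac{f(t)}{(t-w)f'(w)}\Bigl(\frac tw\Bigr)^{N_w}.\]
We have $N_w\leq\varepsilon|w|+C_\varepsilon$ and $|w|\log(e|t|/|w|)\leq|t|$. Therefore
\[|t/w|^{N_w}\leq e^{-N_w}e^{\varepsilon|t|}(1+e|t|)^{C_\varepsilon}.\]
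So the series converges normally, and $e^{z\cdot\zeta}g$ is a section of $\mathcal E_{p-1}$ over $\inte K$ which restricts to $v$. This proves the claim. By induction, $\mathcal E_n$ is locally resolved by a finite free complex in degrees $[-n,0]$.

Define $\zeta_i\in\C^n$ by $\operatorname{Re}z\cdot\zeta_i=-\ip{\xi_i}{z}$, and number $I$ by increasing $|\zeta_i|$. Sparseness says that $i=O((1+|\zeta_i|)^{1/4})$. Round the cube roots of the real coordinates of $\zeta_i$ to odd integers, add $0,2,\dots,2i-2$ to the first of them, and cube again. This gives $i$ distinct points of $S^n$, at distance $O((1+|\zeta_i|)^{11/12})$ from $\zeta_i$. We can therefore choose, inductively, distinct $\zeta_i'\in S^n$ with $|\zeta'_i-\zeta_i|=o(|\zeta_i|)$. Replacing $\zeta_i$ by $\zeta_i'$ does not change $L(\xi)$. So $L(\xi)$ is a direct summand of $\mathcal E_n$.
\end{proof}

\subsection{The Koszul resolution of a box}

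Fix the odd integer $N=8n+5$. For $k\in\Z^{2n}$ put
\[\xi_k=(k_1^N,\dots,k_{2n}^N).\]
We call $k'$ a \emph{neighbour} of $k$ if $\max_j|k_j'-k_j|\leq1$; then $|\xi_{k'}-\xi_k|=o(|\xi_k|)$ as $k\to\infty$. Since $N>4(2n+1)$, the family $(\xi_k)$ stays sparse if each $\xi_k$ is repeated $O(1+|k|)$ times.

A \emph{box} is a product $U=\prod(\alpha_j,\beta_j)\subseteq\R^{2n}$ of non-empty bounded open intervals. Let $h_U(\xi)=\sup_{y\in U}\ip{\xi}{y}$ be its support function. Let $\Lambda_U$ be the sheaf of families $(c(k))_{k\in\Z^{2n}}$ for which $(e^{-h_U(\xi_k)}c(k))_k$ is a section of $\Lambda((\xi_k)_k)$. By \eqref{eq:stalk}, the shifts $\tau_j$ in the variables $k_j$ preserve $\Lambda_U$. Writing $\Ext$ for the exterior algebra on generators $e_1,\dots,e_{2n}$ of degree one, we obtain a complex
\[\Kos(\Lambda_U)=(\Ext\otimes\Lambda_U,\nabla),\qquad\nabla=\sum_je_j\wedge(\tau_j-1).\]
The constant family $c(k)=1$ is a section of $\Lambda_U$ over $U$. It defines a morphism $\C_U\to\Kos(\Lambda_U)$, compatible with inclusions of boxes.

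\begin{lemma}\label{lem:box}
The morphism $\C_U\to\Kos(\Lambda_U)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We use the $\ell^1$-norm of $\xi_k$ in \eqref{eq:stalk}. The stalk $\Lambda_{U,x}$ then consists of the functions that are $O(\prod_jw_{j,\delta}(k_j))$ for some small $\delta>0$, where
\[w_{j,\delta}(l)=\begin{cases}\exp\bigl((\beta_j-x_j-\delta)\,l^N\bigr),&l\geq0,\\ \exp\bigl((x_j-\alpha_j-\delta)\,|l|^N\bigr),&l\leq0.\end{cases}\]
The ratio $w_{j,\delta}/w_{j,\delta/2}$ is summable. So the stalk is preserved by summing in the $j$th variable over any range of $l$ on which $w_{j,\delta/2}(l)\leq w_{j,\delta/2}(k_j)$.

If $x_j\geq\beta_j$, then $w_{j,\delta/2}$ decreases on $\Z$ and tends to zero, and $-\sum_{l\geq k_j}$ is inverse to $\tau_j-1$. If $x_j\leq\alpha_j$, then $\sum_{l<k_j}$ is an inverse. In both cases the Koszul complex is acyclic at $x$. If $x\in U$, every $w_{j,\delta/2}$ increases away from $0$. Summing between $0$ and $k_j$ shows that $\tau_j-1$ is surjective, and its kernel is the analogous space in the remaining variables. Treating the variables in turn, we find that the cohomology consists of the constants.
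\end{proof}

\section{Finitary complexes as solution complexes}\label{sec:existence}

We now construct the systems. Until the end of Subsection \ref{subsec:transfer}, $G$ is a finitary complex on $\C^n$ with compact support in the open ball $B$ of radius $\rho$ around the origin.

\subsection{Finite models in each direction}

\begin{lemma}\label{lem:resolution}
There is a quasi-isomorphism $\mathcal Q\to G$, where $\mathcal Q$ is bounded above and each of its terms is a countable sum of sheaves $\C_U$, with $U\subseteq B$ a box.
\end{lemma}

\begin{proof}
Call a sheaf countably generated if it is a quotient of such a sum. The cohomology sheaves of $G$ have this property: they are generated by the finite-dimensional images of $H^j(U',G)\to H^j(U,G)$, for rational boxes $U\Subset U'\subseteq B$. A subsheaf of a countable sum of sheaves $\C_U$ embeds into a constant sheaf of countable rank. So its sections over each rational box have countable dimension, and it too is countably generated. The property passes to extensions, by lifting generators over countably many smaller boxes.

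Construct $\mathcal Q$ by the usual descending induction, choosing $\mathcal Q^j$ to kill the $j$th cohomology sheaf of the cone of $\mathcal Q^{>j}\to G$. That sheaf is an extension of a subsheaf of $\mathcal Q^{j+1}$ by the $j$th cohomology sheaf of $G$, so countably many boxes suffice.
\end{proof}

Write $\mathcal Q=\bigoplus_{b\in\mathfrak B}\C_{U_b}$ and $h_b=h_{U_b}$. Let $Q$ be the graded vector space with basis $\mathfrak B$. Since boxes are connected, the differential of $\mathcal Q$ comes from a differential $d$ on $Q$, and $db$ is a finite combination of those $b'$ with $U_b\subseteq U_{b'}$. For an open half-space $H$, let $Q(H)$ be the subcomplex spanned by the $b$ with $U_b\cap H\neq\emptyset$. A non-empty convex open set has compactly supported cohomology $\C$, placed in degree $2n$. Hence, compatibly with inclusions of half-spaces,
\begin{equation}\label{eq:halfspace}
H^j(Q(H))\cong H_c^{j+2n}(H,G).
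\end{equation}

\begin{definition}
A linear operator $A$ on $Q$ has \emph{loss at most $\eta$ at} $\xi\in\R^{2n}$ if $h_{b'}(\xi)\geq h_b(\xi)-\eta|\xi|$ whenever $b'$ occurs in $Ab$.
\end{definition}

The differential has loss zero, and losses add under composition. The loss depends only on the direction of $\xi$. Replacing a unit vector $u$ by another one $u'$ increases it by at most $2\rho|u-u'|$, because every $h_b$ is $\rho$-Lipschitz.

\begin{lemma}\label{lem:model}
For every unit vector $u$ and every $\eta>0$, there are an idempotent chain map $\pi\colon Q\to Q$ of finite rank and an operator $s$ of degree $-1$, both of loss at most $\eta$ at $u$, such that
\[1-\pi=ds+sd,\qquad s^2=s\pi=\pi s=0.\]
The image of $\pi$ lies in a range of degrees bounded in terms of $n$ and the range of degrees of $G$.
\end{lemma}

\begin{proof}
Put $F_r=Q(\{\ip{u}{\cdot}>r\eta/2\})$ for $r\in\Z$. It is spanned by the $b$ with $h_b(u)>r\eta/2$, so the $F_r$ form a finite decreasing filtration of $Q$. By \eqref{eq:halfspace}, Lemma \ref{lem:wilder}(3) and the compactness of the support of $G$, the maps $H^*(F_r)\to H^*(F_{r-1})$ have finite rank. The groups $H^*(F_r)$ lie in a fixed range of degrees.

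We put the filtered complex into normal form, as in \cite{Bar}. The cocycles of each degree carry two finite flags, formed by their intersections with the $F_r$ and by the subspaces $dF_r$. Choose a basis adapted to both. For each basis vector which is a coboundary, take the largest $r$ such that it lies in $dF_r$, and choose a primitive in $F_r$. We obtain a basis of $Q$, adapted to the filtration, which consists of single cocycles and of pairs $(e,de)$.

The level of a basis vector is the largest $r$ for which it lies in $F_r$. Call a pair long if the level of $de$ exceeds that of $e$ by at least two. Each single cocycle and each long pair contributes to the rank of one of the finitely many relevant maps $H^*(F_r)\to H^*(F_{r-1})$. So there are finitely many of them, and they lie in a fixed range of degrees. Let $\pi$ be the projection onto their span. Put $s(de)=e$ for the other pairs, and $s=0$ on all remaining basis vectors. Then $\pi F_r\subseteq F_r$ and $sF_r\subseteq F_{r-1}$, which gives the bound on the loss.
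\end{proof}

We call such a pair $(\pi,s)$ a \emph{model}. By compactness of the sphere, for each $m\geq1$ there is a finite set $\Sigma_m$ of models such that at every $\xi$ one of them has loss at most $1/m$. Let $\mathcal T_m$ be the finite set consisting of $d$ and of the operators in $\Sigma_1,\dots,\Sigma_m$. Enumerate $\mathfrak B$, and let $Q_l$ be the span of its first $l$ elements. Choose strictly increasing sequences of positive integers $l_m\leq\Theta_m$ such that:
\begin{itemize}
\item the image of every idempotent $\pi$ from $\Sigma_1,\dots,\Sigma_m$ lies in $Q_{l_m}$;
\item every product of at most $2n+1$ elements of $\mathcal T_m$, restricted to $Q_{l_m}$, has Hilbert--Schmidt norm at most $\Theta_m$ with respect to the basis $\mathfrak B$.
\end{itemize}
For $k\in\Z^{2n}$, put $m(k)=\max\{m:\Theta_m\leq\Theta_1+|k|\}$, and let $\mu(k)$ be the maximum of $m(k')$ over the neighbours $k'$ of $k$. Then $m(k)\to\infty$ as $k\to\infty$, while $\Theta_{\mu(k)}=O(1+|k|)$. Choose $(\pi_k,s_k)\in\Sigma_{m(k)}$ with loss at most $1/m(k)$ at $\xi_k$. The subcomplex $V_k=\pi_kQ$ has dimension $O(1+|k|)$.

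Define Euclidean norms on $Q$ by
\[\Bigl\|\sum c_bb\Bigr\|_k^2=\sum|c_b|^2e^{-2h_b(\xi_k)}.\]
Let $A$ be a product of at most $2n+1$ elements of $\mathcal T_{\mu(k)}$, with loss at most $\eta$ at $\xi_k$. In the orthonormal basis $e^{h_b(\xi_k)}b$, its non-zero matrix entries are multiplied by $e^{h_b(\xi_k)-h_{b'}(\xi_k)}\leq e^{\eta|\xi_k|}$. This gives the basic estimate
\begin{equation}\label{eq:estimate}
\|Ac\|_k\leq C(1+|k|)\,e^{\eta|\xi_k|}\,\|c\|_k\qquad(c\in Q_{l_{\mu(k)}}),
\end{equation}
with $C$ independent of $k$ and $A$. Moreover, if $k'$ is a neighbour of $k$ and $k\to\infty$, then $\pi_{k'}$ and $s_{k'}$ have loss $o(1)$ at $\xi_k$, and the norms $\|\cdot\|_k$ and $\|\cdot\|_{k'}$ agree up to a factor $e^{o(|\xi_k|)}$.

\subsection{Construction of the perfect complex}\label{subsec:transfer}

\begin{theorem}\label{thm:compact}
There is a perfect complex $\mathcal L$ on $\C^n$ with $\DR(\mathcal L)\cong G$. Its range of degrees, in the sense of Definition \ref{def:perfect}, is bounded in terms of $n$ and that of $G$.
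\end{theorem}

\begin{proof}
Let $\Pi$ be the graded space of all functions $\Z^{2n}\to\Ext\otimes Q$. The operators $d$, $\pi=(\pi_k)$ and $s=(s_k)$ act on it pointwise, with the usual sign rule, and $\nabla$ anticommutes with $d$. Put $\Pi'=\pi\Pi$. Since $\nabla$ raises the exterior degree, $(\nabla s)^{2n+1}=0$. Define
\[p=\pi\sum_{r=0}^{2n}(-\nabla s)^r\colon\Pi\to\Pi',\qquad D=d+p\nabla\colon\Pi'\to\Pi'.\]
The homological perturbation lemma \cite{Cra} states that $D^2=0$ and $p(d+\nabla)=Dp$.

Each $e_j$ can occur only once in a product. So the components of $(pc)(k)$ and of $((D-d)c)(k)$ are sums of boundedly many terms
\[\pm\pi_ks_{k^{(1)}}\cdots s_{k^{(r)}}\,c(k'),\qquad r\leq2n,\]
where $k^{(1)},\dots,k^{(r)},k'$ are neighbours of $k$, and $c(k')$ stands for one of its exterior components. By \eqref{eq:estimate} and the sentence following it,
\begin{equation}\label{eq:pD}
\|(pc)(k)\|_k,\ \|(Dc)(k)\|_k\ \leq\ e^{o(|\xi_k|)}\max_{k'}\|c(k')\|_{k'}\qquad(k\to\infty).
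\end{equation}
Here $k'$ runs over the neighbours of $k$, and the $c(k')$ are required to lie in $\Ext\otimes Q_{l_{\mu(k)}}$. For $c\in\Pi'$, where $D$ is defined, this requirement is automatic.

Let $\mathcal L$ be the graded sheaf of families of holomorphic functions $v(k)$ with values in $\Ext\otimes V_k$ such that
\[\|v(k)(z)\|_k\leq C_{K,\varepsilon}\,e^{-\ip{\xi_k}{z}+\varepsilon|\xi_k|}\qquad(z\in K)\]
for all compact $K$ and all $\varepsilon>0$. By \eqref{eq:pD}, $D$ preserves $\mathcal L$. It has constant coefficients, so it is $\Di$-linear. The complex $\mathcal L$ is bounded by Lemma \ref{lem:model}. Choosing orthonormal bases identifies each of its terms with $L(\xi)$ for a sparse family $\xi$. Hence $\mathcal L$ is perfect by Proposition \ref{prop:Lperfect}, with the asserted range of degrees. By Lemma \ref{lem:poincare}, $\DR(\mathcal L)$ is quasi-isomorphic to the subcomplex $\mathcal N\subseteq\mathcal L$ of locally constant families.

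On the other hand, let $\mathcal A=\bigoplus_b\Kos(\Lambda_{U_b})$, with the total differential $d+\nabla$. By Lemmas \ref{lem:resolution} and \ref{lem:box}, $G\cong\mathcal Q\cong\mathcal A$. Both $\mathcal A$ and $\mathcal N$ are subsheaves of constant sheaves, with stalks $\Pi$ and $\Pi'$ respectively. We will show that $p$ induces a quasi-isomorphism $\mathcal A\to\mathcal N$.

Fix $x\in\C^n$. Say that $c\colon\Z^{2n}\to Q$ has \emph{margin} $\delta>0$ if
\[\|c(k)\|_k=O\bigl(e^{-\ip{\xi_k}{x}-\delta|\xi_k|}\bigr).\]
By \eqref{eq:stalk}, we have $\mathcal A_x=\Ext\otimes A_x$ and $\mathcal N_x=\Ext\otimes N_x$, where
\begin{align*}
A_x&=\{c:c\text{ has a margin, and takes values in a single }Q_l\},\\
N_x&=\{c:c\text{ has a margin, and }c(k)\in V_k\text{ for all }k\}.
\end{align*}
A fixed $Q_l$ is contained in $Q_{l_{\mu(k)}}$ for all but finitely many $k$. So \eqref{eq:pD} shows that $p(\mathcal A_x)\subseteq\mathcal N_x$. The map $p$ respects the finite filtrations by exterior degree. Passing to the graded pieces, it suffices to prove that
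\[\pi\colon(A_x,d)\to(N_x,d)\]
is a quasi-isomorphism.

Given $\delta>0$, fix $m_0>4/\delta$. For every $k$ choose $(\pi'_k,s'_k)\in\Sigma_{m_0}$ with loss at most $1/m_0$ at $\xi_k$, and let $\pi',s'$ be the resulting pointwise operators. For all but finitely many $k$ we have $\pi'_k,s'_k\in\mathcal T_{\mu(k)}$. So by \eqref{eq:estimate}, a product of at most two of $\pi,s,\pi',s'$ takes an element of $A_x$ or $N_x$ with margin $\delta$ to a function with margin $\delta/4$. Since $\Sigma_{m_0}$ is finite, $\pi'$ always takes values in $Q_{l_{m_0}}$, and $s'$ takes functions with values in a single $Q_l$ to functions of the same kind.

Let $c\in N_x$ be a cocycle with margin $\delta$. Then $a=\pi'c$ is a cocycle in $A_x$, and
\[c-\pi a=\pi(1-\pi')c=d(\pi s'c),\qquad\pi s'c\in N_x.\]
This proves surjectivity on cohomology. Next let $a\in A_x$ be a cocycle with $\pi a=dw$, where $w\in N_x$ and both $a$ and $w$ have margin $\delta$. Then $a=\pi a+dsa=d(w+sa)$, and so
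\[a=\pi'a+ds'a=d(\pi'w+\pi'sa+s'a).\]
The three summands in the bracket belong to $A_x$. This proves injectivity.
\end{proof}

\subsection{The Riemann--Hilbert correspondence}

\begin{corollary}\label{cor:Phi}
If $G$ is a finitary complex on a complex manifold, then $\Phi(G)$ is perfect.
\end{corollary}

\begin{proof}
If $G$ has compact support in $\C^n$, then $\Phi(G)\cong\mathcal L$ by Theorem \ref{thm:compact} and Proposition \ref{prop:reconstruction}. In general, Lemma \ref{lem:extension} shows that $\Phi(G)$ is locally a direct summand of such a complex, with a uniform range of degrees.
\end{proof}

Let $\mathsf{Perf}_{\mathrm{fin}}(\Di_X)$ be the full subcategory of $\Db(\Di)$ consisting of the perfect complexes $M$ for which the cohomology of $\Sol(M)$ has stalks of countable dimension.

\begin{theorem}\label{thm:main}
Let $X$ be a complex manifold. For $F\in\Db(\C_X)$ the following are equivalent.
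\begin{enumerate}
\item $F$ is finitary.
\item $\RHom(F,\Oo)$ is a perfect complex of $\Di$-modules.
\item The cohomology of $F$ has stalks of countable dimension, and $F\cong\Sol(M)$ for a perfect complex $M$.
\end{enumerate}
Moreover,
\[\Sol\colon\mathsf{Perf}_{\mathrm{fin}}(\Di_X)^{\mathrm{op}}\longrightarrow\Db_{\mathrm{fin}}(\C_X)\]
is an equivalence of categories, with quasi-inverse $\RHom(-,\Oo)$.
\end{theorem}

\begin{proof}
Let $\mathsf P$ be the category of perfect complexes whose de Rham cohomology has stalks of countable dimension. By Lemma \ref{lem:Phi}, Proposition \ref{prop:reconstruction} and Corollary \ref{cor:Phi}, the functor $\DR\colon\mathsf P\to\Db_{\mathrm{fin}}(\C_X)$ is an equivalence with quasi-inverse $\Phi$. The same holds on every open subset, and $\Oo\in\mathsf P$. So for $M\in\mathsf P$ the natural morphism
\[\Sol(M)=\RHom_{\Di}(M,\Oo)\to\RHom(\DR(M),\DR(\Oo))=\DR(M)^\vee\]
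is bijective on the cohomology of every open set, and hence is an isomorphism. By \eqref{eq:dual} it follows that $M^*\in\mathsf P$. Since duality is an involution, $\mathsf P=\mathsf{Perf}_{\mathrm{fin}}(\Di_X)$. Thus $\Sol\cong\DR\circ(-)^*$ is an anti-equivalence, with quasi-inverse $F\mapsto\Phi(F)^*$.

Finally, $\DR(\Phi(F)^*)\cong\Sol(\Phi(F))\cong F^\vee$. Therefore $\Phi(F)^*\cong\Phi(F^\vee)\cong\RHom(F,\Oo)$ by Lemma \ref{lem:Phi}. This proves the last assertion, the equivalence of (1) and (3), and that (1) implies (2). The remaining implication is Proposition \ref{prop:necessary}.
\end{proof}

\begin{corollary}
A homeomorphism $X\to Y$ of complex manifolds induces an equivalence $\mathsf{Perf}_{\mathrm{fin}}(\Di_X)\simeq\mathsf{Perf}_{\mathrm{fin}}(\Di_Y)$.
\end{corollary}

\begin{proof}
The right hand side in Theorem \ref{thm:main} depends only on the topology.
\end{proof}

\begin{remark}\label{rem:free}
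Suppose that $F$ agrees near $x$ with a compactly supported finitary complex on $\C^n$. Then $\RHom(F,\Oo)$ is isomorphic near $x$ to a bounded complex of \emph{free} modules of finite rank. Indeed, it is of the form $\mathcal L$ by Lemma \ref{lem:Phi}. The filtration of $\mathcal L$ by exterior degree has graded pieces $\Ext^r\otimes\mathcal L_0[-r]$ for a single perfect complex $\mathcal L_0$. So the class of $\mathcal L$ in $K_0(\Di_x)$ is $\sum_r(-1)^r\binom{2n}{r}[\mathcal L_0]=0$, and adding contractible complexes makes all the terms free. This covers $\R$-constructible complexes, which can be cut off along a cube, and the constant sheaves on compact locally contractible subsets of $\C^n$. We do not decide whether direct summands can be avoided for every finitary complex.
\end{remark}

\section{Local cohomology}\label{sec:local}

We conclude by applying Theorem \ref{thm:main} to constant sheaves on subsets. A space $Z$ is \emph{cohomologically locally connected} (over $\C$) if every neighbourhood $N$ of a point contains a neighbourhood $N'$ of that point such that the maps $\widetilde H^j(N,\C)\to\widetilde H^j(N',\C)$ in reduced sheaf cohomology vanish.

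\begin{theorem}\label{thm:local}
Let $Z\subseteq X$ be closed, and let $\iota\colon U\to X$ be the inclusion of its complement. The following are equivalent.
\begin{enumerate}
\item $Z$ is cohomologically locally connected.
\item $\RG_Z(\Oo)$ is perfect over $\Di$.
\item $\mathrm R\iota_*\Oo_U$ is perfect over $\Di$.
\end{enumerate}
In that case, the solution complexes of these two systems are $\C_Z$ and $\C_U$ respectively.
\end{theorem}

\begin{proof}
The colimit of the groups $\widetilde H^j(N,\C)$ over the neighbourhoods of a point is zero. So a restriction map of finite rank becomes zero after further restriction, and (1) says that $\C_Z$ is finitary. Apply Theorem \ref{thm:main} to $\RG_Z(\Oo)=\RHom(\C_Z,\Oo)$ and $\mathrm R\iota_*\Oo_U=\RHom(\C_U,\Oo)$. The equivalence of (2) and (3) follows from the triangle $\RG_Z(\Oo)\to\Oo\to\mathrm R\iota_*\Oo_U$.
\end{proof}

\begin{example}
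Every locally contractible closed set satisfies the conditions. This includes closed convex sets and closed topological submanifolds, however wildly embedded. A Cantor set does not satisfy them, and neither does a convergent sequence of distinct points together with its limit. Taking $Z$ to be the Koch curve, we obtain a perfect complex whose solution spaces have dimension at most one, but whose solution sheaf is not $\R$-constructible.
\end{example}

The next result shows that a large class of domains carries functions with the same local behaviour as the theta function on the upper half plane.

\begin{corollary}
Let $U\subseteq\C^n$ be a pseudoconvex open set whose complement is cohomologically locally connected, for instance a Jordan domain in $\C$ or a pseudoconvex domain with continuous boundary. Every point of $\partial U$ has a neighbourhood $W$ on which there are a finite matrix $A$ with entries in $\Di(W)$ and a vector $\theta=(\theta_1,\dots,\theta_r)\in\Oo(U\cap W)^r$ such that:
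\begin{enumerate}
\item every germ of $\iota_*\Oo_U$ at a point of $W$ has the form $\sum P_l\theta_l$, with germs $P_l$ of $\Di$;
\item at points of $U\cap W$, the holomorphic solutions of $Au=0$ are the scalar multiples of $\theta$;
\item at points of $W\setminus U$, the only germ of a holomorphic solution is zero.
\end{enumerate}
\end{corollary}

\begin{proof}
By pseudoconvexity, $\mathrm R\iota_*\Oo_U=\iota_*\Oo_U$. This module is perfect by Theorem \ref{thm:local}, and hence locally finitely presented. Let $\theta$ be the vector of generators and $A$ the matrix of relations in a presentation over $W$. Then (1) holds, and the solution sheaf of $A$ is $\mathcal Hom_{\Di}(\iota_*\Oo_U,\Oo)\cong\C_U$. On $U\cap W$ the vector $\theta$ is a solution, and its germs are non-zero since they generate $\Oo$. This gives (2) and (3).
\end{proof}

\begin{corollary}\label{cor:plane}
Let $K\subseteq\C$ be compact with connected complement $U$. Then $K$ is locally connected if and only if $\iota_*\Oo_U$ is a perfect $\Di$-module.
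\end{corollary}

\begin{proof}
Open subsets of $\C$ are Stein, so $\mathrm R\iota_*\Oo_U=\iota_*\Oo_U$. For a closed disc $D$, the set $K\cap D$ has connected complement. By Alexander duality, it has no cohomology in positive degrees. For a smaller concentric disc $D'$, the map $H^0(K\cap D,\C)\to H^0(K\cap D',\C)$ has finite rank if and only if only finitely many components of $K\cap D$ meet $D'$.

If $K$ is locally connected, this finiteness follows from the compactness of $K\cap D'$. Conversely, suppose that it holds for all discs, and centre $D$ at a point of $K$. The component of that point in $K\cap D$ is then a neighbourhood of it in $K$. So every point has arbitrarily small connected neighbourhoods, and $K$ is locally connected. The claim now follows from Theorem \ref{thm:local}.
\end{proof}

\begin{remark}
Corollary \ref{cor:plane} applies to filled Julia sets of polynomials and to the Mandelbrot set. It restates their local connectedness as a finiteness property of a $\Di$-module; we do not claim that this property is easier to verify.
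\end{remark}

\end{document}
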